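\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\mdim}{\mathrm{mdim}}
\newcommand{\widim}{\mathrm{Widim}}
\newcommand{\urdim}{\overline{\mathrm{rdim}}}
\newcommand{\lrdim}{\underline{\mathrm{rdim}}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\Inv}{\mathscr{M}^T(\mathcal{M})}

\begin{document}

\title{Mean dimension with potential of instantons on $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the space of $SU(2)$ anti-self-dual connections on $\R^4$ with curvature bounded by one has mean dimension $1/\pi^2$.
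More generally, we compute its mean dimension with potential for every continuous potential, and we prove the double variational principle for it.
We also show that no invariant measure has rate distortion dimension $1/\pi^2$.
The main tool is a deformation theory for random instantons which does not require a spectral gap.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Backgrounds}

Gromov \cite{Gromov} introduced mean dimension in order to measure spaces of bounded solutions of elliptic equations on noncompact manifolds.
Such a space is usually infinite dimensional, and mean dimension counts its parameters per unit volume.
Two nonlinear examples have been studied in depth.

\begin{itemize}
\item \textbf{Brody curves.}
The space of one-Lipschitz holomorphic maps $\mathbb{C}\to\mathbb{C}P^N$ has mean dimension $2(N+1)\rho$, where $\rho$ is the largest energy density \cite{MT-Brody,T-Brody}.
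To understand why a dimension should be a supremum of integrals, Tsukamoto \cite{T-potential} introduced mean dimension with potential.
Extending \cite{LT}, he proved a double variational principle for it under the marker property.
He later showed that the rate distortion dimension of a random Brody curve is at most $2(N+1)$ times its mean energy, and that equality occurs at every energy level below the maximal one \cite{T-random}.

\item \textbf{Instantons on the cylinder.}
The space of anti-self-dual connections on $\R\times S^3$ with curvature bounded by $d$ was studied in \cite{MT-instanton,T-YM}.
For all but countably many $d$, its mean dimension is eight times the largest instanton density \cite{T-YM}.
\end{itemize}

Both formulas involve an extremal problem which, as far as we know, is unsolved.
Both proofs need a linearized operator to be uniformly invertible.
On the cylinder this comes from the positive scalar curvature.
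For Brody curves it is arranged by gluing in rational curves.

This paper treats instantons on flat $\R^4$, where there is no uniform spectral gap and there are reducible solutions.
We obtain the mean dimension as an explicit number.
To our knowledge this has not been done before for a nonlinear moduli space of this kind with positive mean dimension.
We also determine the mean dimension with every potential, and we decide whether a measure of maximal dimension exists.

\subsection{The space of instantons and its dimensions}

Let $\g=\mathfrak{su}(2)$ with the norm $|\xi|^2=-\tr\xi^2$.
For a connection $A$ on $\R^4\times SU(2)$ set $|F_A|^2=\sum_{i<j}|F_{ij}|^2$.
We call $A$ \textbf{anti-self-dual (ASD)} if $F_A^+=0$.
Its instanton density is then $|F_A|^2/8\pi^2$. Let
\[ \M=\{A \mid F_A^+=0,\ |F_A|\le 1 \text{ on } \R^4\}/\text{gauge equivalence}, \]
with the topology of $C^\infty$ convergence on compact sets up to gauge.
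We use the same letter for a connection and its class.
The space $\M$ is compact, and $\R^4$ acts on it by the translations $T^xA=A(\cdot+x)$.
Let $\Inv$ be the set of invariant Borel probability measures.
We define a metric $\bd$ and a continuous function $\psi$ on $\M$ by
\[ \bd(A,B)=\inf_g\|g(A)-B\|_{L^2(B_1)},\qquad \psi(A)=\frac{|F_A(0)|^2}{\pi^2}. \]
Here $g$ runs over gauge transformations, $B_r(x)$ is the Euclidean ball, and $B_r=B_r(0)$.

We recall the definitions of \cite{T-potential,T-Rd}.
For a continuous $\varphi:\M\to\R$ and $R>0$ set
\begin{gather*}
\bd_R(A,B)=\sup_{x\in[0,R)^4}\bd(T^xA,T^xB),\qquad \varphi_R(A)=\int_{[0,R)^4}\varphi(T^xA)\,dx,\\
\widim_\varepsilon(\M,\bd_R,\varphi_R)=\inf_{\Phi}\max_{A\in\M}\left(\dim_{\Phi(A)}P+\varphi_R(A)\right).
\end{gather*}
The infimum is over continuous maps $\Phi$ from $\M$ to finite simplicial complexes $P$ whose fibers have $\bd_R$-diameter less than $\varepsilon$, and $\dim_pP$ is the largest dimension of a simplex containing $p$.
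The \textbf{mean dimension with potential} is
\[ \mdim(\M,T,\varphi)=\lim_{\varepsilon\to0}\lim_{R\to\infty}R^{-4}\,\widim_\varepsilon(\M,\bd_R,\varphi_R). \]
It does not depend on the metric. For $\varphi=0$ it is the mean dimension $\mdim(\M,T)$.

Let $X$ be a random element of $\M$ with law $\mu\in\Inv$.
Take the infimum of the mutual information $I(X;Y)$ over random maps $Y:[0,R)^4\to\M$ with
\[ \mathbb{E}\left(R^{-4}\int_{[0,R)^4}\bd(T^xX,Y_x)\,dx\right)<\varepsilon. \]
Divide it by $R^4$ and let $R\to\infty$.
The limit is the \textbf{rate distortion function} $\mathsf{R}(\bd,\mu,\varepsilon)$.
The upper and lower limits of $\mathsf{R}(\bd,\mu,\varepsilon)/\log(1/\varepsilon)$ as $\varepsilon\to0$ are the \textbf{rate distortion dimensions} $\urdim(\bd,\mu)$ and $\lrdim(\bd,\mu)$.

\subsection{Statement of the main results}

\begin{theorem}[\textbf{Main result}]\label{main}
For every continuous function $\varphi:\M\to\R$,
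\begin{align*}
\mdim(\M,T,\varphi)&=\max_{\mu\in\Inv}\int(\psi+\varphi)\,d\mu\\
&=\sup_{\mu\in\Inv}\left(\urdim(\bd,\mu)+\int\varphi\,d\mu\right)\\
&=\sup_{\mu\in\Inv}\left(\lrdim(\bd,\mu)+\int\varphi\,d\mu\right).
\end{align*}
In particular
\[ \mdim(\M,T)=\frac1{\pi^2}. \]
\end{theorem}

Together with Theorem \ref{variational} below, this shows that $\bd$ minimizes the last two expressions among all compatible metrics.
So the double variational principle \cite[Conjecture 1.4]{T-Rd} holds for $\M$, although the action has fixed points.

Equilibrium states, however, need not exist.

\begin{theorem}[\textbf{No measure of maximal dimension}]\label{nomax}
Every $\mu\in\Inv$ satisfies $\urdim(\bd,\mu)<1/\pi^2$.
\end{theorem}

\subsection{Main ingredients of the proof}

We use one general result of mean dimension theory.
It extends \cite[Corollary 1.7]{T-potential} to continuous groups.

\begin{theorem}[{Tsukamoto \cite[Theorem 1.3]{T-Rd}}]\label{variational}
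For every continuous action of $\R^d$ on a compact metrizable space, every compatible metric $\bd'$ and every continuous function $\varphi$, the mean dimension with potential $\varphi$ is at most the supremum of $\lrdim(\bd',\mu)+\int\varphi\,d\mu$ over invariant probability measures $\mu$.
\end{theorem}

We prove two complementary inequalities.
The first is a gauge theoretic counterpart of the Ruelle inequality of \cite{T-random}.

\begin{theorem}[$\subset$ Theorem \ref{ruelle refined}]\label{ruelle}
For every $\mu\in\Inv$ we have $\urdim(\bd,\mu)\le\int\psi\,d\mu$.
\end{theorem}

\begin{theorem}[$=$ Theorem \ref{lower restated}]\label{lower}
For every $\mu\in\Inv$ and every continuous $\varphi$ we have $\int(\psi+\varphi)\,d\mu\le\mdim(\M,T,\varphi)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Theorems \ref{variational}, \ref{ruelle} and \ref{lower} give a closed chain of inequalities between the four quantities.
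The maximum exists because $\Inv$ is compact.
We have $\psi\le1/\pi^2$. The connection
\[ A=\tfrac12(x_1\,dx_2-x_3\,dx_4)\,\xi,\qquad \xi=\mathrm{diag}(\sqrt{-1},-\sqrt{-1}), \]
is ASD, satisfies $|F_A|\equiv1$ and is a fixed point of $T$.
Hence $\max_\mu\int\psi\,d\mu=1/\pi^2$.
\end{proof}

The integral of $\psi$ appears because of the index theorem.
It is the mean density of the $L^2$ zero modes of the linearized equation.
The difficulty is to pass between these zero modes and actual solutions.
\begin{itemize}
\item For Theorem \ref{ruelle} we relax the Coulomb gauge condition by a sparse family of linear functionals.
The relaxed condition can be imposed uniformly, even near reducible connections.
\item For Theorem \ref{lower} we must invert $\nabla_A^*\nabla_A$, although a random instanton may be almost flat on arbitrarily large regions.
The ergodic theorem shows that large regions of this kind are far from most points.
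This gives an inverse on spaces with polynomial weights adapted to $A$.
\end{itemize}
The second step is in the spirit of the minimal radius in stochastic homogenization \cite{GNO}.
We count zero modes with concentration operators, as in Landau \cite{Landau}.

\subsection{Future directions}

We treat only the group $SU(2)$.
For a general compact group, an analogue of Theorem \ref{lower} would have to deal with nonabelian reductions of the holonomy.
It would also be interesting to describe the measures for which Theorem \ref{ruelle} is an equality, and to know whether Theorem \ref{nomax} has an analogue for Brody curves.

\subsection{Organization of the paper}

In \S\ref{prelim} we prepare the index formula and study reducible connections.
Theorem \ref{ruelle} is proved in \S\ref{sec ruelle}.
In \S\ref{sec linear} we develop the linear theory without a spectral gap.
We use it to prove Theorem \ref{lower} in \S\ref{sec lower} and Theorem \ref{nomax} in \S\ref{sec nomax}.

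\section{Gauge theoretic preliminaries}\label{prelim}

\subsection{Compactness}

Our basic reference is \cite{DK}.
We regard $SU(2)$ as the unit quaternions and $\g$ as the imaginary quaternions.
Gauge transformations act by $g(A)=gAg^{-1}-dg\,g^{-1}$.
The volume of a set $Z$ is $|Z|$.

By Uhlenbeck's theorem \cite{Uhlenbeck} and elliptic regularity, the connections in $\M$ are real analytic in local Coulomb gauges, and each $|\nabla_A^kF_A|$ is bounded by a universal constant.
Hence their forms in the radial gauge centered at $0$ are real analytic on $\R^4$.
These forms make up a compact subset $\widetilde\M$ of $C^\infty_{\mathrm{loc}}$, and $\M=\widetilde\M/SU(2)$.
Local H\"older norms are always taken in radial gauges on balls of a fixed size.
Local elliptic estimates and heat kernel estimates are then uniform over $\M$.

The function $\bd$ is a continuous pseudo-metric.
If $\bd(A,B)=0$, a minimizing sequence $g$ is bounded in $W^{1,2}(B_1)$, and a weak limit is a gauge equivalence over $B_1$.
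By analyticity of the radial forms, $A=B$ in $\M$.
So $\bd$ is a compatible metric.

We call $A$ \textbf{reducible} if $d_Au=0$ for some nonzero $u:\R^4\to\g$.
Let $\M^*$ be the set of irreducible points, and set
\[ \kappa(A)=\inf\left\{\|d_Au\|^2_{L^2(B_1)} \,\middle|\, u\in W^{1,2}(B_1,\g),\ \|u\|_{L^2(B_1)}=1\right\}. \]
This is a continuous function on $\M$.
A parallel section over $B_1$ is constant in the radial gauge, so by analyticity it extends to a parallel section over $\R^4$.
Hence $\M^*=\{\kappa>0\}$.

\subsection{Zero modes and the index formula}

For a $\g$-valued $1$-form $a$ set
\[ D_Aa=(d_A^*a,\sqrt2\,d_A^+a),\qquad \Q(a)=(0,\sqrt2\,(a\wedge a)^+). \]
If $D_Aa+\Q(a)=0$ then $A+a$ is ASD.
We call solutions of $D_Aa=0$ \textbf{zero modes}.
The Weitzenb\"ock formulas are
\begin{equation}\label{weitz}
D_AD_A^*=\nabla_A^*\nabla_A,\qquad D_A^*D_A=\nabla_A^*\nabla_A+\mathcal{F},\qquad (\mathcal{F}a)_i=-2\sum_j[F_{ij},a_j].
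\end{equation}
The first operator acts on four copies of the adjoint bundle.

Let $I_1,I_2,I_3$ be the complex structures on $\R^4$ associated with the standard self-dual $2$-forms.
They commute with the skew-symmetric matrices of anti-self-dual $2$-forms, and
\begin{equation}\label{quaternion}
D_Aa=0\iff d_A^*a=d_A^*I_1a=d_A^*I_2a=d_A^*I_3a=0.
\end{equation}
In particular each $I_j$ preserves zero modes.

Let $\Pi_A$ be the orthogonal projection onto the $L^2$ zero modes.
It has a smooth kernel $\Pi_A(x,y)$, and $\tr\Pi_A(x,x)\le C_0$ for a universal constant $C_0$.
The next lemma is a case of the index theorems of Connes and Roe \cite{Connes,Roe}. We include the short proof.

\begin{lemma}\label{index}
For every finite invariant Borel measure $\mu$ on $\M$,
\[ \int\tr\Pi_A(0,0)\,d\mu(A)=\int\psi\,d\mu. \]
\end{lemma}

\begin{proof}
Let $k_t(A)$ and $k_t'(A)$ be the traces at $(0,0)$ of the kernels of $e^{-tD_A^*D_A}$ and $e^{-tD_AD_A^*}$.
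If $G_A$ is the kernel of $D_Ae^{-tD_A^*D_A/2}$, then
\[ \frac{d}{dt}(k_t-k_t')=\int_{\R^4}\left(|G_A(0,y)|^2-|G_A(y,0)|^2\right)dy. \]
Since $|G_A(0,y)|=|G_{T^yA}(-y,0)|$, this has mean zero.
So $\int(k_t-k_t')\,d\mu$ does not depend on $t$.

As $t\to0$, the heat expansion and (\ref{weitz}) give, uniformly on $\M$,
\[ k_t-k_t'\to\frac{\tr\mathcal{F}(0)^2}{2(4\pi)^2}=\frac{32|F_A(0)|^2}{32\pi^2}=\psi(A). \]
As $t\to\infty$, $k_t$ decreases to $\tr\Pi_A(0,0)$.
Also $k_t'$ decreases to $0$, because no nonzero parallel section is in $L^2$.
\end{proof}

\subsection{Reducible connections}

Let $A\in\M$ be reducible.
After a gauge transformation, $A$ takes values in $\R\xi$.
Then $F_A=\beta\xi$ for a closed bounded anti-self-dual form $\beta$.
Its coefficients are harmonic, hence constant.
So $A$ is equivalent to $A_\beta=\frac12\sum_{i,j}\beta_{ij}x_i\,dx_j\,\xi$, and it is a fixed point of $T$.

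The next lemma uses the standard Kuranishi model at a reducible connection \cite[Chapter 4]{DK}.
Perturbations of constant fields on tori have also been studied in physics \cite{GGP}.

\begin{lemma}\label{reducible}
If $0<|\beta\xi|<1$, the Dirac measure at $A_\beta$ is a weak$^*$ limit of ergodic measures concentrated on $\M^*$.
\end{lemma}

\begin{proof}
In suitable oriented orthonormal coordinates, $\beta=2\pi\ell^{-2}(dx_1\wedge dx_2-dx_3\wedge dx_4)$ with $\ell>0$.
So $A_\beta$ descends to a connection $A$ on a bundle $L\oplus L^{-1}$ with $c_2=2$ over the torus $\R^4/\ell\Z^4$.
We work on this torus.

The index of $D_A$ is $8c_2=16$.
By (\ref{weitz}) its cokernel is the space $(\Lambda^0\oplus\Lambda^+)\xi$ of constant forms.
Hence $\ker D_A=\Lambda^1\xi\oplus H$, where $H$ consists of off-diagonal forms and has real dimension $16$.

The operator $\mathbf{i}=\frac12\mathrm{ad}\,\xi$ is a complex structure on $H$ commuting with the $I_j$.
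So $H\cong\mathbb{C}^2\otimes\mathbb{C}^4$, with the operators $\mathbf{i}I_j$ acting on the first factor as the Pauli matrices, up to sign.
For $b\in H$, the projection of $\Q(b)$ to the cokernel lies in $\Lambda^+\xi$.
Its components are nonzero constant multiples of
\[ m_j(b)=\langle\mathbf{i}I_jb,b\rangle_{L^2}\qquad(j=1,2,3). \]
Take $b_0=e_1\otimes e_1'+e_2\otimes e_2'$ with orthonormal pairs $(e_1,e_2)$ and $(e_1',e_2')$.
Then $m_j(b_0)=0$, and the three gradients $2\mathbf{i}I_jb_0$ are orthogonal and nonzero.

For $t\in\R$, $b\in H$ and a $1$-form $c$ of class $C^{1,1/2}$, set
\[ \Psi(t,b,c)=D_Ac+\Q(b+tc)\in\mathrm{im}\,D_A\oplus\Lambda^+\xi. \]
There is $c_0$ with $\Psi(0,b_0,c_0)=0$, and the derivative in $(b,c)$ at this point is onto.
The implicit function theorem and elliptic regularity give a smooth family of ASD connections $A_t=A+tb_t+t^2c_t$.

We claim that the lift of $A_t$ to $\R^4$ is irreducible for small $t\ne0$.
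Otherwise its curvature is parallel for a sequence of nonzero $t\to0$.
The component $(F_{A_t})_{12}$ has the form $2\pi\ell^{-2}(\xi+t\xi'+O(t^2))$, so we would get $d_A\xi'+[b_0,\xi]=0$.
But $[b_0,\xi]=-2\mathbf{i}b_0$ is a nonzero element of $H$, hence orthogonal to $d_A\xi'$. This proves the claim.

For small $t$ the lift lies in $\M$.
The invariant probability measure on its compact orbit is ergodic, and it tends to the Dirac measure at $A_\beta$.
\end{proof}

\section{Ruelle inequality for instantons: proof of Theorem \ref{ruelle}}\label{sec ruelle}

We prove a refinement which will also be used for Theorem \ref{nomax}. Set
\[ \mathcal{Y}=\{A\in\M\mid |F_A|\equiv1\},\qquad L_Aa=\langle F_A,d_Aa\rangle. \]
Thus $2L_A$ is the linearization of $|F_A|^2$.
Let $\Pi_A'$ be the orthogonal projection onto the $L^2$ zero modes satisfying $L_Aa=0$.

\begin{theorem}[$\supset$ Theorem \ref{ruelle}]\label{ruelle refined}
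Let $\mu\in\Inv$.
\begin{enumerate}
\item $\urdim(\bd,\mu)\le\int_{\M^*}\tr\Pi_A(0,0)\,d\mu=\int_{\M^*}\psi\,d\mu$.
\item If $\mu(\mathcal{Y})=1$, then $\urdim(\bd,\mu)\le\int_{\M^*}\tr\Pi_A'(0,0)\,d\mu$.
\end{enumerate}
\end{theorem}

The equality in (1) is Lemma \ref{index}.

\subsection{Preparations on gauge fixing}

\begin{lemma}\label{coarse}
For each $\delta>0$ there is $C_\delta$ with the following property.
For every integer $R\ge1$, the space $\M$ has a Borel partition into at most $C_\delta^{R^4}$ sets such that, if $A$ and $B$ lie in the same set, then $B$ is gauge equivalent over $[-2,R+2]^4$ to $A+a$ with $\|a\|_{C^2}\le\delta$.
\end{lemma}

\begin{proof}
For $A\in\widetilde\M$ and $p\in\Z^4$, let $g_p^A$ put $A$ into the radial gauge centered at $p$, with $g_p^A(p)=1$.
Consider the forms $g_p^A(A)$ on $B_3(p)$ and, for $|p-q|\le4$, the transition functions $g_p^A(g_q^A)^{-1}$ on $B_3(p)\cap B_3(q)$.
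After translation they range over fixed totally bounded subsets of $C^3$.
Cover these subsets by finitely many closed sets of diameter at most $\delta'$.
Prescribing one such set for each $p,q\in[-5,R+5]^4$, we cover $\widetilde\M$ by at most $C_\delta^{R^4}$ closed sets.

If $A$ and $B$ lie in one of them, set $h_p=(g_p^A)^{-1}g_p^B$.
Then $h_p(B)-A$ and $h_p-h_q$ are $O(\delta')$ in $C^3$.
Take a periodic partition of unity $\chi_p$ subordinate to the balls $B_2(p)$.
Let $h$ be the radial projection of the quaternion $\sum_p\chi_ph_p$ to $SU(2)$.
Then $h(B)-A=O(\delta')$ in $C^2$ over $[-2,R+2]^4$.
Choose $\delta'$ small, project the closed sets to $\M$, and make them disjoint.
\end{proof}

Fix an integer $J\ge2$ and $A\in\M$.
For $p\in J\Z^4$ take a frame of the adjoint bundle which is parallel along the rays from $p$.
Multiplying it by a fixed nonnegative bump function, we get $L^2$-orthonormal sections $e_{p,1},e_{p,2},e_{p,3}$ supported in $B_1(p)$.
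Set $Vu=\sum_{p,k}\langle u,e_{p,k}\rangle e_{p,k}$.

\begin{lemma}\label{slice}
There are $\delta_0,C>0$, depending only on $J$, with the following property.
If $a$ is smooth and $\|a\|_{C^2(\R^4)}\le\delta\le\delta_0$, then $A+a$ is gauge equivalent to $A+\hat a$ with
\[ \|\hat a\|_{C^1}\le C\delta,\qquad d_A^*\hat a=\sum_{p,k}t_{p,k}e_{p,k}\quad(t_{p,k}\in\R). \]
\end{lemma}

\begin{proof}
A parallel section on the cube $p+[-J/2,J/2]^4$ which is orthogonal to the three sections $e_{p,k}$ is zero.
By Rellich's theorem and the compactness of $\widetilde\M$, it follows that $\nabla_A^*\nabla_A+V\ge c$ on $L^2(\R^4)$, with $c=c(J)>0$.

Let $(\nabla_A^*\nabla_A+V)u=f$ with $f$ of compact support.
Put $w(x)=e^{-\tau|x-y|}$ and pair the equation with $w^2u$, as in \cite{CT}. This gives
\[ (c-\tau^2-C\tau)\|wu\|_{L^2}^2\le\|wf\|_{L^2}\|wu\|_{L^2}. \]
For small $\tau$ we get $\|u\|_{L^2(B_1(y))}\le C\sup|f|$ for every $y$.
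By Schauder estimates and a limit, $\nabla_A^*\nabla_A+V$ has a bounded right inverse $C^{0,1/2}\to C^{2,1/2}$.

Write $\hat a=e^u(A+a)-A=a-d_Au+N(u,d_Au,a)$, where $N$ vanishes to second order.
The equation $d_A^*\hat a=Vu$ reads
\[ (\nabla_A^*\nabla_A+V)u=d_A^*a+d_A^*N(u,d_Au,a). \]
The contraction principle solves it with $\|u\|_{C^{2,1/2}}\le C\delta$. The solution is smooth by elliptic regularity.
\end{proof}

\subsection{Proof of Theorem \ref{ruelle refined}}

Set $H_A=D_A^*D_A$ in case (1), and $H_A=D_A^*D_A+L_A^*L_A$ in case (2).
Fix $\gamma,m\in(0,1)$ and $J\ge2$.
Constants $C$ may depend on these three numbers.
Let $P_A$ be the spectral projection of $H_A$ for $[0,m^2]$, and set $h_m(A)=\tr P_A(0,0)$.
Elliptic estimates show that $h_m$ is bounded.
It is a Borel function because $H_A$ is strong resolvent continuous on $\widetilde\M$.
As $m\to0$ it decreases to $\tr\Pi_A(0,0)$ in case (1), and to $\tr\Pi_A'(0,0)$ in case (2).

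Put $\Lambda=[0,R]^4$ and $\overline{\bd}_R(A,B)=R^{-4}\int_\Lambda\bd(T^xA,T^xB)\,dx$.

\begin{claim}\label{count}
There are $\delta,C>0$ such that the following holds for each $\varepsilon\in(0,1)$ and all sufficiently large integers $R$.
Let $W$ be a subset of one of the sets of Lemma \ref{coarse}, with $W\subset\mathcal{Y}$ in case (2), and let $A\in W$.
Then $W$ is covered by at most $(C/\varepsilon)^{n(A)}$ sets of $\overline{\bd}_R$-diameter at most $\varepsilon/2$, where
\[ n(A)=\frac1{1-\gamma}\int_\Lambda h_m(T^xA)\,dx+3\left(\frac RJ+3\right)^4. \]
\end{claim}

\begin{proof}
For $B\in W$ take the form $a$ of Lemma \ref{coarse}, cut it off outside $[-1,R+1]^4$, and apply Lemma \ref{slice}.
We obtain $\hat a$ and $(t_{p,k})$ such that $A+\hat a$ represents $B$ over $[-1,R+1]^4$.

The operator $S=1_\Lambda P_A1_\Lambda$ is nonnegative and has trace $\int_\Lambda h_m(T^xA)\,dx$.
Let $\pi$ be the projection onto the span of its eigenvectors with eigenvalue at least $1-\gamma$.
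Take a cutoff $\chi$ supported in $\Lambda$, equal to $1$ on $[1,R-1]^4$, with $0\le\chi\le1$ and $|d\chi|\le C$. Set
\[ \Theta(B)=\left(\pi(\chi\hat a),\ (t_{p,k})_{\dist(p,\Lambda)<1}\right). \]
This lies in a ball of radius $CR^2$ in a Euclidean space of dimension at most $n(A)$.

Let $B'\in W$ have data $\hat a'$ and $t'$, and put $b=\hat a-\hat a'$.
Subtracting the two ASD equations gives $|d_A^+b|\le C\delta|b|$ on $\Lambda$.
Hence, in $L^2$ norms,
\[ \|D_A(\chi b)\|\le|\Theta(B)-\Theta(B')|+C\delta\|\chi b\|+CR^{3/2}. \]
In case (2), the identity $\langle F_B-F_{B'},F_B+F_{B'}\rangle=0$ gives $|L_Ab|\le C\delta(|b|+|\nabla_Ab|)$ on $\Lambda$.
By (\ref{weitz}) we have $\|\nabla_A(\chi b)\|\le\|D_A(\chi b)\|+C\|\chi b\|$.
So in both cases
\[ \langle H_A\chi b,\chi b\rangle\le C\left(|\Theta(B)-\Theta(B')|^2+\delta^2\|\chi b\|^2+R^3\right). \]
On the other hand
\begin{align*}
\|\chi b\|^2&=\langle S\chi b,\chi b\rangle+\|(1-P_A)\chi b\|^2\\
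&\le\|\pi(\chi b)\|^2+(1-\gamma)\|\chi b\|^2+m^{-2}\langle H_A\chi b,\chi b\rangle.
\end{align*}
For small $\delta$ we can absorb the terms containing $\|\chi b\|^2$.
This gives $\|\chi b\|\le C(|\Theta(B)-\Theta(B')|+R^{3/2})$.
The part of $[-1,R+1]^4$ where $\chi\ne1$ has volume $O(R^3)$.
So the Cauchy--Schwarz inequality yields
\[ \overline{\bd}_R(B,B')\le C\left(R^{-2}|\Theta(B)-\Theta(B')|+R^{-1/2}\right). \]
It remains to cover the ball of radius $CR^2$ by $(C/\varepsilon)^{n(A)}$ sets whose diameter is a small multiple of $\varepsilon R^2$.
\end{proof}

Intersect the sets of Lemma \ref{coarse} with $\M^*$, and also with $\mathcal{Y}$ in case (2).
In each resulting set $W$ of positive measure, choose $A_W$ such that $n(A_W)$ is at most the average of $n$ over $W$.
Apply Claim \ref{count} with $A=A_W$.
By taking closures and differences, we can make the covering a Borel partition of $W$.

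The reducible points are fixed by $T$.
So they can be divided into $N(\varepsilon)$ Borel sets of $\overline{\bd}_R$-diameter at most $\varepsilon/2$, with $N(\varepsilon)$ independent of $R$.

Choose a point in each of all these pieces.
Let $Y_x$ be the translate by $x$ of the point chosen in the piece containing $X$.
The distortion is less than $\varepsilon$, and the Shannon entropy of $Y$ gives
\[ I(X;Y)\le\log\left(C_\delta^{R^4}+N(\varepsilon)\right)+\log(C/\varepsilon)\int_{\M^*}n\,d\mu. \]
Divide by $R^4$ and let $R\to\infty$. Then divide by $\log(1/\varepsilon)$ and let $\varepsilon\to0$. We get
\[ \urdim(\bd,\mu)\le\frac1{1-\gamma}\int_{\M^*}h_m\,d\mu+\frac3{J^4}. \]
Letting $\gamma,m\to0$ and $J\to\infty$ proves the theorem. \qed

\section{Linear theory without a spectral gap}\label{sec linear}

\subsection{Regular points}

Let $\eta\in(0,1)$ be a small universal constant, to be fixed in the proof of Lemma \ref{weighted}.
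Let $\kappa_0>0$ and $s_0\ge8$ satisfy $\kappa_0s_0^2\ge1/\eta$.

Given $A\in\M$, we call $x\in\R^4$ \textbf{weak} if $\kappa(T^xA)<\kappa_0$.
We call $x$ \textbf{regular} if, for every $r\ge s_0$, the weak points in $B_r(x)$ have volume at most $\eta|B_r|$.
By Fatou's lemma, the set of pairs $(A,x)$ with $x$ regular is closed.

\begin{lemma}\label{regular}
Let $\mu$ be ergodic with $\mu(\M^*)=1$, and let $\gamma>0$.
We can choose $\kappa_0$ and $s_0$ so that $\mu\{A\mid 0\text{ is regular}\}>1-\gamma$.
\end{lemma}

\begin{proof}
Choose $\kappa_0$ with $\mu\{\kappa<\kappa_0\}<\eta$.
By the pointwise ergodic theorem for balls, every sufficiently large $s_0$ works.
\end{proof}

\subsection{A weighted maximum principle}

In the rest of this section, constants $C$ may depend on $\kappa_0$ and $s_0$, but not on $A$.

\begin{lemma}\label{weighted}
Let $Z$ be a nonempty set of regular points of $A$.
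Put $s(y)=s_0+\dist(y,Z)$, and let $0\le k\le10$.
For every continuous $f$ with $|f|\le s^{-k-2}$, the equation $\nabla_A^*\nabla_Au=f$ has a unique solution with $\sup s^k|u|<\infty$.
It satisfies $|u|+|\nabla_Au|\le Cs^{-k}$, with $C$ independent of $Z$.
\end{lemma}

\begin{proof}
We first prove an a priori estimate for $(\nabla_A^*\nabla_A+\tau)u=f$, uniformly in $\tau\ge0$.
Fix $y$ and put $r=s(y)/4\ge2$.
Let $M$ and $\Phi$ be the suprema of $|u|$ and $|f|$ over $B_{2r}(y)$.
Below $c$ denotes universal constants.

Kato's inequality gives $-\Delta|u|\le|f|$. Therefore
\begin{equation}\label{submean}
|u(y)|^2\le cr^{-4}\int_{B_{r-1}(y)}|u|^2+cr^4\Phi^2.
\end{equation}
Pairing the equation with $u$ times the square of a cutoff, we obtain
\[ r^{-4}\int_{B_{r+1}(y)}|\nabla_Au|^2\le c\left(r^{-2}M^2+r^2\Phi^2\right). \]
If $x\in B_r(y)$ is not weak, then $\int_{B_1(x)}|u|^2\le\kappa_0^{-1}\int_{B_1(x)}|\nabla_Au|^2$.
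The ball $B_r(y)$ lies in $B_{8r}(z)$ for some $z\in Z$, and $8r\ge s_0$.
So the weak points of $B_r(y)$ have volume at most $c\eta r^4$.
Integrating over $x\in B_r(y)$, we get
\[ r^{-4}\int_{B_{r-1}(y)}|u|^2\le c\left(\eta+\kappa_0^{-1}r^{-2}\right)M^2+c\kappa_0^{-1}r^2\Phi^2. \]
Since $\kappa_0^{-1}r^{-2}\le16\eta$, this and (\ref{submean}) give
\[ |u(y)|\le c\sqrt\eta\,M+Cr^2\Phi. \]
We now fix $\eta$ so that $c\sqrt\eta\le2^{-11}$.
On $B_{2r}(y)$ we have $s\ge s(y)/2$. Hence
\[ \sup s^k|u|\le\tfrac12\sup s^k|u|+C\sup s^{k+2}|f|. \]
If the left-hand side is finite, it is therefore at most $2C\sup s^{k+2}|f|$.
This proves uniqueness.

If $f$ has compact support and $\tau>0$, the $L^2$ solution decays exponentially by Kato's inequality, so the estimate applies to it.
Let $\tau\to0$, and then approximate a general $f$ by cutoffs.
Interior estimates on unit balls give a convergent subsequence and the bound on $\nabla_Au$.
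\end{proof}

\subsection{Decay of the projection}

\begin{lemma}\label{kernel}
If $x$ is a regular point of $A$, then
\[ |\Pi_A(y,x)|\le C(1+|y-x|)^{-10}\qquad(y\in\R^4). \]
Moreover every bounded zero mode $b$ satisfies $b(x)=\int\Pi_A(x,y)b(y)\,dy$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a unit vector in the fiber at $x$, and set $\phi(y)=e^{-D_A^*D_A}(y,x)\zeta$.
Both $\phi$ and $D_A\phi$ have Gaussian decay.
For a bounded zero mode $b$, the pairing of $e^{-tD_A^*D_A}(\cdot,x)\zeta$ with $b$ is independent of $t$.
So $\langle\phi,b\rangle=\langle\zeta,b(x)\rangle$.

Solve $\nabla_A^*\nabla_Au=D_A\phi$ by Lemma \ref{weighted}, with $Z=\{x\}$ and $k=10$.
By (\ref{weitz}), $\phi-D_A^*u$ is a zero mode, and it is bounded by $C(1+|y-x|)^{-10}$.
Integration by parts gives $\langle\phi-D_A^*u,b\rangle=\langle\zeta,b(x)\rangle$ for every bounded zero mode $b$.
All $L^2$ zero modes are bounded, so $\phi-D_A^*u=\Pi_A(\cdot,x)\zeta$.
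Both assertions follow.
\end{proof}

\section{Deformation of random instantons: proof of Theorem \ref{lower}}\label{sec lower}

\begin{theorem}[$=$ Theorem \ref{lower}]\label{lower restated}
For every $\mu\in\Inv$ and every continuous $\varphi$,
\begin{equation}\label{goal}
\int(\psi+\varphi)\,d\mu\le\mdim(\M,T,\varphi).
\end{equation}
\end{theorem}

\subsection{Reduction}

It is enough to prove (\ref{goal}) when
\begin{equation}\label{special}
\mu\text{ is ergodic},\quad\mu(\M^*)=1,\quad\sup|F_A|\le\lambda\ \ \mu\text{-a.e. for some }\lambda<1.
\end{equation}
Indeed, the measures satisfying (\ref{goal}) form a closed convex set.
The rescaling $A_i(x)\mapsto tA_i(tx)$, $t<1$, multiplies curvature bounds by $t^2$ and tends to the identity of $\M$ as $t\to1$.
So the case (\ref{special}) gives all ergodic measures on $\M^*$.
The other ergodic measures are the Dirac measures at the points $A_\beta$.
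They are covered by Lemma \ref{reducible} and continuity in $\beta$.
The Krein--Milman theorem then gives all of $\Inv$.

From now on we assume (\ref{special}).
Fix $\gamma\in(0,1/4)$, and take $\kappa_0,s_0$ from Lemma \ref{regular}.
We will choose a large $K$, then a small $\delta$, and then a small $\varepsilon$.
Constants $C$ may depend on $\gamma,\kappa_0,s_0$, and constants $C_K$ may also depend on $K$.
None of them depends on $A$, $R$ or $\delta$.

\subsection{Localized zero modes}

For $j\in\Z^4$ let $\Lambda_j=Kj+[0,K]^4$.
Let $\Lambda_j'$ be the concentric cube of side $(1-2\gamma)K$.
Given $A\in\M$, let $Z_j$ be the set of regular points in $\Lambda_j'$, and consider
\[ S_j=1_{Z_j}\Pi_A1_{Z_j},\qquad 0\le S_j\le1. \]
Let $E_j$ be the span of its eigenvectors with eigenvalue at least $1/2$.
Then $\dim E_j\ge\Tr S_j-2\Tr(S_j-S_j^2)$, and
\[ \Tr(S_j-S_j^2)=\int_{x\in Z_j}\int_{y\notin Z_j}|\Pi_A(y,x)|^2\,dy\,dx\le C_0|\Lambda_j\setminus Z_j|+CK^{-12}. \]
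Here the part $y\in\Lambda_j$ is estimated by $\int|\Pi_A(y,x)|^2dx=\tr\Pi_A(y,y)$, and the part $y\notin\Lambda_j$ by Lemma \ref{kernel}.
So for large $K$
\[ \dim E_j\ge\int_{\Lambda_j}\tr\Pi_A(y,y)\,dy-3C_0|\Lambda_j\setminus Z_j|-1. \]
The mean of $|\Lambda_j\setminus Z_j|$ is at most $9\gamma K^4$.
By Lemma \ref{index}, the right-hand side has mean at least $K^4(\int\psi\,d\mu-28C_0\gamma)$ for large $K$.

Let $R=lK$ with $l\in\mathbb{N}$.
Below $i$ and $j$ run over $\{0,\dots,l-1\}^4$.
By averaging we find $A$ with $|F_A|\le\lambda$ such that $E=\bigoplus_jE_j$ satisfies
\begin{equation}\label{choice}
\dim E+\varphi_R(A)\ge R^4\left(\int(\psi+\varphi)\,d\mu-28C_0\gamma\right).
\end{equation}
We fix this $A$.
If $E=0$, the estimate (\ref{width}) below is trivial, so we assume $E\ne0$.

For $v=(v_j)\in E$ set $\|v\|=\max_j\|v_j\|_{L^2}$ and $b_v=\sum_j\Pi_Av_j$.
By the definition of $E_j$ and Lemma \ref{kernel},
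\begin{gather}
\tfrac12\|v_j\|_{L^2}^2\le\|\Pi_Av_j\|_{L^2}^2\le\|v_j\|_{L^2}^2,\label{diagonal}\\
|\Pi_Av_j(y)|\le CK^2\left(1+\dist(y,Z_j)\right)^{-10}\|v_j\|_{L^2}.\label{decay}
\end{gather}
Let $\Lambda_j''$ be the $\gamma K/2$-neighborhood of $\Lambda_j'$.
Integrating and summing (\ref{decay}), we get
\begin{equation}\label{tails}
\|\Pi_Av_j\|_{L^2(\R^4\setminus\Lambda_j'')}\le CK^{-6}\|v_j\|_{L^2},\qquad
\Big\|\sum_{i\ne j}\Pi_Av_i\Big\|_{L^2(\Lambda_j)}\le CK^{-6}\|v\|.
\end{equation}

\subsection{The nonlinear equation}

Put $Z=\bigcup_jZ_j$ and $s(y)=s_0+\dist(y,Z)$.
The sums $\sum_j(1+\dist(y,\Lambda_j))^{-8}$ are uniformly bounded.
So (\ref{decay}) gives $|b_v|\le C_K\|v\|s^{-2}$.

Let $G$ be the solution operator of Lemma \ref{weighted} for this $Z$ and $k=2$.
Consider the equation
\[ a=b_v-D_A^*G\Q(a) \]
in the Banach space of continuous forms with the norm $\|a\|_*=\sup s^2|a|$.
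By Lemma \ref{weighted},
\[ \|D_A^*G(\Q(a)-\Q(a'))\|_*\le C(\|a\|_*+\|a'\|_*)\|a-a'\|_*. \]
Hence for small $\delta$ and $\|v\|\le\delta$, the contraction principle gives a solution $a_v$.
It depends continuously on $v$ and satisfies
\begin{equation}\label{small}
\sup|a_v|\le C_K\delta,\qquad\sup|a_v-b_v|\le C_K\delta^2.
\end{equation}
We have $D_Aa_v+\Q(a_v)=0$, so $A_v=A+a_v$ is ASD.
By elliptic regularity $a_v$ is smooth and $|\nabla_Aa_v|\le C_K\delta$.
Thus for small $\delta$ we have $|F_{A_v}|\le\lambda+C_K\delta\le1$.
So $v\mapsto A_v$ is a continuous map from the closed $\delta$-ball of $E$ to $\M$.
By (\ref{small}) and the uniform continuity of $\varphi$, we may also assume
\begin{equation}\label{potential}
\varphi_R(A_v)\ge\varphi_R(A)-\gamma R^4.
\end{equation}

\subsection{Separation modulo gauge}

\begin{claim}\label{separation}
If $K$ is large and $\delta$ is small, there is $\varepsilon>0$, independent of $R$, such that for $\|v\|,\|v'\|\le\delta$
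\[ \bd_R(A_v,A_{v'})<\varepsilon\ \Longrightarrow\ \|v-v'\|\le\delta/2. \]
\end{claim}

\begin{proof}
The pseudo-metric $\inf_g\|g(B)-B'\|_{L^2([0,K]^4)}$ is continuous on the compact space $\M$.
Choose $\varepsilon$ so that it is less than $\delta^2$ whenever $\bd(B,B')<\varepsilon$.

Put $w=v-v'$, $a=a_v$ and $a'=a_{v'}$, and fix $j$ with $w_j\ne0$.
In this proof $\|\cdot\|_j$ denotes the $L^2(\Lambda_j)$ norm.
There is a gauge transformation $g$ on $\Lambda_j$ such that $e=g(A_v)-A_{v'}$ satisfies $\|e\|_j\le\delta^2$.
In quaternion notation
\begin{equation}\label{gauge}
d_Ag=ga-a'g-eg.
\end{equation}
Write $g=g_0+u$ with $g_0$ real and $u$ in $\g$.
Then $d_Ag=dg_0+d_Au$, and both terms have norm at most $C_K\delta$.

Since $Z_j\ne\emptyset$, some point $x$ within distance $s_0$ of $Z_j$ is not weak.
For large $K$ we have $B_1(x)\subset\Lambda_j$, and so $\|u\|_{L^2(B_1(x))}\le\kappa_0^{-1/2}\|d_Au\|_j$.
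Apply the scalar Poincar\'e inequality on $\Lambda_j$ to $|u|$, using $|d|u||\le|d_Au|$. This gives
\begin{equation}\label{poincare}
\|u\|_j\le CK^3\|d_Au\|_j.
\end{equation}
In particular $\|u\|_j\le C_K\delta$.
The Poincar\'e inequality also shows that $g_0$ is within $C_K\delta$ of a constant in $L^2(\Lambda_j)$.
Since $g$ is a unit quaternion, after changing its sign if necessary we have $\|g-1\|_j\le C_K\delta$.
Now the imaginary part of (\ref{gauge}) and (\ref{small}) give
\begin{equation}\label{exact}
\|b_w-d_Au\|_j\le C_K\delta^2.
\end{equation}
By (\ref{diagonal}) and (\ref{tails}) we have $\|b_w\|_j\le C\delta$.
So for small $\delta$, (\ref{poincare}) and (\ref{exact}) give $\|u\|_j\le CK^3\delta$.

Take a cutoff $\chi$ supported in the interior of $\Lambda_j$, equal to $1$ on $\Lambda_j''$, with $0\le\chi\le1$ and $|d\chi|\le1$.
We test (\ref{exact}) against $\chi\Pi_Aw_j$.
Since $d_A^*\Pi_Aw_j=0$, integration by parts and (\ref{tails}) give
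\[ |\langle d_Au,\chi\Pi_Aw_j\rangle|\le CK^{-6}\|u\|_j\|w_j\|_{L^2}\le CK^{-3}\delta\|w_j\|_{L^2}. \]
On the other hand, by (\ref{diagonal}) and (\ref{tails}),
\[ \langle b_w,\chi\Pi_Aw_j\rangle\ge\tfrac12\|w_j\|_{L^2}^2-CK^{-6}\delta\|w_j\|_{L^2}. \]
Therefore $\|w_j\|_{L^2}\le CK^{-3}\delta+C_K\delta^2$.
This is at most $\delta/2$ if we take $K$ large and then $\delta$ small.
\end{proof}

\subsection{Proof of Theorem \ref{lower restated}}

We use Gromov's lemma on the width of balls \cite[\S1.1]{Gromov}.
It says that a closed ball of radius $\delta$ in an $n$-dimensional normed space has no continuous map to a polyhedron of dimension less than $n$ whose fibers all have diameter at most $\delta/2$.

Let $\Phi:\M\to P$ be a continuous map to a finite simplicial complex whose fibers have $\bd_R$-diameter less than $\varepsilon$.
By Claim \ref{separation}, the fibers of $v\mapsto\Phi(A_v)$ have diameter at most $\delta/2$.
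So some $\Phi(A_v)$ lies outside the $(\dim E-1)$-skeleton of $P$.
With (\ref{potential}), this gives
\begin{equation}\label{width}
\widim_\varepsilon(\M,\bd_R,\varphi_R)\ge\dim E+\varphi_R(A)-\gamma R^4.
\end{equation}
Since $\varepsilon$ does not depend on $R$, we can let $R\to\infty$ and use (\ref{choice}):
\[ \mdim(\M,T,\varphi)\ge\int(\psi+\varphi)\,d\mu-(28C_0+1)\gamma. \]
The constant $C_0$ is universal, so letting $\gamma\to0$ proves the theorem. \qed

\section{No measure of maximal dimension: proof of Theorem \ref{nomax}}\label{sec nomax}

A measure of maximal dimension would have to satisfy $|F_A|\equiv1$.
We show that this condition removes a positive density of zero modes.

\begin{lemma}\label{constraint}
If $A\in\mathcal{Y}$ has a regular point for some admissible choice of $\kappa_0$ and $s_0$, then $\Pi_A'\ne\Pi_A$.
\end{lemma}

\begin{proof}
For a $\g$-valued $1$-form $a$, define a real $1$-form by
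\[ \alpha(a)_i=\sum_j\langle F_{ij},a_j\rangle. \]
Since $d_A^*F_A=0$, we have $d^*\alpha(a)=-L_Aa$.
Since $F_A$ is anti-self-dual, $\alpha(I_ka)=I_k\alpha(a)$ for $k=1,2,3$.

Suppose $\Pi_A'=\Pi_A$, and let $a$ be an $L^2$ zero mode.
Then $L_A$ annihilates $a$ and each $I_ka$, so $d^*\alpha(a)=d^*I_k\alpha(a)=0$.
Apply (\ref{quaternion}) and (\ref{weitz}) with the trivial connection.
They show that the coefficients of $\alpha(a)$ are harmonic.
They are also in $L^2$, so $\alpha(a)=0$.

In particular $\alpha$ annihilates the columns of $\Pi_A(\cdot,y)$ for every $y$.
By the reproducing formula of Lemma \ref{kernel}, $\alpha(b)$ vanishes at a regular point $x$ for every \emph{bounded} zero mode $b$.

Now take $b_j=F_{j1}$.
The Yang--Mills equation gives $d_A^*b=0$.
The Bianchi identity gives $d_Ab=-\nabla_1F_A$, which is anti-self-dual.
So $b$ is a bounded zero mode. But
\[ \alpha(b)_1=-\sum_j|F_{1j}|^2=-\tfrac12|F_A|^2=-\tfrac12 \]
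everywhere. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nomax}]
Suppose $\urdim(\bd,\mu)\ge1/\pi^2$.
By Theorem \ref{ruelle refined} (1), $\mu(\M^*)=1$ and $|F_A(0)|=1$ almost everywhere.
Invariance and continuity give $\mu(\mathcal{Y})=1$.
Then Theorem \ref{ruelle refined} (2) and Lemma \ref{index} show that
\[ \int\tr(\Pi_A-\Pi_A')(0,0)\,d\mu\le0. \]
The operator $\Pi_A-\Pi_A'$ is an orthogonal projection.
By invariance, for almost every $A$ its kernel has trace zero almost everywhere on the diagonal.
Hence $\Pi_A'=\Pi_A$ almost everywhere.

Choose an ergodic component $\nu$ of $\mu$ for which this still holds and $\nu(\M^*\cap\mathcal{Y})=1$.
By Lemma \ref{regular}, the origin is regular with positive $\nu$-probability.
This contradicts Lemma \ref{constraint}.
\end{proof}

\end{document}
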